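\documentclass[10pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{mathptmx}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{rmk}{Remark}

\newcommand{\Fibgen}{\mathrm{Fibgen}}
\newcommand{\Deg}{\mathrm{Deg}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Alb}{\mathrm{Alb}}

\title{On the fibering genus and the birational degree of hyper-Kähler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a projective hyper-Kähler manifold of dimension $2n\geq 4$ and fibering genus $g$ is birational to a hypersurface of degree at most $C_n\,g^{2n}$. No assumption is made on the Mumford--Tate group, the Picard number, the second Betti number or the deformation type. The fibering genus is therefore polynomially equivalent to the least degree of a birational model. As a consequence, the hyper-Kähler manifolds of dimension at least $4$ with bounded fibering genus form a birationally bounded family.
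\end{abstract}

\section{Introduction}
We work over $\mathbb C$. A \emph{fibration} is a dominant rational map with irreducible general fiber. Its fibers are always taken on a smooth model where the map is a morphism. The \emph{fibering genus} $\Fibgen(X)$ of a projective manifold $X$, introduced by Voisin~\cite{Voisin}, is the least $g$ such that $X$ has a fibration into curves of genus $g$. It is one of the measures of irrationality whose study grew out of~\cite{BDELU}.

Let $X$ be a projective hyper-Kähler manifold of dimension $2n$, with Beauville--Bogomolov--Fujiki form $q$. Voisin shows in~\cite[Section 2.3]{Voisin} that one always has
\begin{equation}\label{EqVoisin}
\Fibgen(X)\geq n.
\end{equation}
She obtains a better bound under a genericity assumption, which Bai sharpened as follows.

\begin{thm}[Bai~\cite{Bai}]\label{ThmBai}
If $b_{2,tr}(X)\geq 5$ and the Mumford--Tate group of $H^2(X,\mathbb Q)_{tr}$ is maximal, then
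\[\Fibgen(X)\geq \min\left\{ n+\left\lceil\frac{-1+\sqrt{8n-7}}{2}\right\rceil,\ 2^{\lfloor\frac{ b_{2,tr}(X)-3}{2}\rfloor}\right\}.\]
\end{thm}

In a given dimension, these lower bounds take only finitely many values. Much more is known for surfaces: by Ein and Lazarsfeld~\cite{EL}, a $K3$ surface of Picard number $1$ and degree $d$ has fibering genus of order $\sqrt d$.

Our main result is a lower bound of this second kind which holds for \emph{every} projective hyper-Kähler manifold of dimension at least $4$. We define the \emph{birational degree} $\Deg(X)$ of a projective manifold of dimension $N$ to be the least degree of a hypersurface in $\mathbb P^{N+1}$ birational to $X$. If the sections of a line bundle $L$ on some smooth model of $X$ define a birational map, then $\Deg(X)\leq\vol(L)$ by generic projection.

\begin{thm}\label{ThmMain}
For every $n\geq 2$ there is a constant $c_n>0$ such that every projective hyper-Kähler manifold $X$ of dimension $2n$ satisfies
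\[c_n\,\Deg(X)^{\frac1{2n}}\ \leq\ \Fibgen(X)\ \leq\ \binom{\Deg(X)-1}{2}.\]
\end{thm}

Since $\Deg(X)$ bounds the degree of irrationality, we also get $\mathrm{Irr}(X)\leq(\Fibgen(X)/c_n)^{2n}$. Because Theorem~\ref{ThmMain} applies to all members of a family, and not only to the very general ones, it yields a finiteness theorem.

\begin{thm}\label{ThmFinite}
Fix $g$. The projective hyper-Kähler manifolds $X$ with $\dim X\geq4$ and $\Fibgen(X)\leq g$ belong to finitely many deformation classes. There is a number $d(g)$ such that each of them is birational to a hyper-Kähler manifold carrying a nef and big line bundle $L$ with $q(L)\leq d(g)$.
\end{thm}

In particular, in each dimension $2n\geq 4$, the bound of Theorem~\ref{ThmBai} can be replaced by any given number outside a birationally bounded family, and none of its hypotheses is needed there. Theorems~\ref{ThmMain} and~\ref{ThmFinite} fail for $n=1$, because of elliptic $K3$ surfaces.

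The proof has two parts. The first one does not use the symplectic form.

\begin{thm}\label{ThmDichotomy}
Let $X$ be a projective manifold of dimension $N\geq2$ with trivial canonical bundle, whose tangent bundle is stable for some polarization. Let $f:X\dashrightarrow B$ be a fibration into curves of genus $g\geq2$. Then at least one of the following statements is true:\\
(a) $\Deg(X)\leq C_N\,g^N$, where $C_N$ depends only on $N$;\\
(b) there is a fibration $B\dashrightarrow B'$ with $\dim B'>0$ such that the very general fiber of $X\dashrightarrow B'$ is not of general type.
\end{thm}

By Amerik and Campana~\cite[Théorème 2.1]{AC}, (b) is impossible in Picard number $1$. So (a) also holds for all simply connected Calabi--Yau manifolds of Picard number $1$. For hyper-Kähler manifolds, the second part of the proof deals with (b).

\begin{prop}\label{PropCaseB}
Let $X$ be a projective hyper-Kähler manifold of dimension $2n\geq4$, with a fibration into curves of genus $g$ satisfying (b). Then $X$ is birational to a hyper-Kähler manifold carrying a nef and big line bundle $L$ with $q(L)\leq C'_n\,g^2$ and $L^{2n}\leq C'_n\,g^{2n}$, where $C'_n$ depends only on $n$.
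\end{prop}

This proposition uses two recent results, which are needed nowhere else: the hyper-Kähler SYZ theorem of Engel--Mauri~\cite{EM} and OpenAI~\cite{OAI}, and the work of Engel, Filipazzi, Greer, Mauri and Svaldi~\cite{EFGMS} on Lagrangian fibrations.

\begin{proof}[Proof of Theorem~\ref{ThmMain} assuming Theorem~\ref{ThmDichotomy} and Proposition~\ref{PropCaseB}]
Projection from a general line fibers a hypersurface of degree $\delta$ into plane curves of degree $\delta$. This gives the upper bound.

Let $g=\Fibgen(X)$. We have $g\geq2$ by (\ref{EqVoisin}), and $T_X$ is stable since $X$ has a Ricci-flat metric with irreducible holonomy. So Theorem~\ref{ThmDichotomy} applies. In case (a) we are done. In case (b), let $L$ be as in Proposition~\ref{PropCaseB}. The system $|mL|$ is birational for some $m$ depending only on $n$ \cite[Theorem 5.9]{KolPairs}, hence $\Deg(X)\leq m^{2n}C'_n\,g^{2n}$.
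\end{proof}

\begin{rmk}
The constants $c_n$ come from boundedness theorems and are not explicit, so Theorem~\ref{ThmMain} does not recover Theorem~\ref{ThmBai} when $\Deg(X)$ is small. We do not claim that the exponent $\frac1{2n}$ is optimal. The exact analogue of the Ein--Lazarsfeld bound would be that $d(g)$ can be taken of order $g^2$ in each dimension. We prove this only in case (b). In case (a), our bound on $\Deg(X)$ is polynomial but our bound on $q(L)$ is ineffective.
\end{rmk}

Theorem~\ref{ThmDichotomy} is proved in Section~\ref{SecEnlarge}, by enlarging the fibers step by step. The jet estimate used there adapts the Wronskian argument of Arakelov~\cite{Arakelov}, with slopes taken along movable curves as in~\cite{CP}. Towers of Mori fiber spaces were used to bound elliptic Calabi--Yau varieties in~\cite{BDCS}. Proposition~\ref{PropCaseB} is proved in Section~\ref{SecLag}, and Theorem~\ref{ThmFinite} in Section~\ref{SecFinite}.

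\section{Enlarging a fibration with fibers of general type}\label{SecEnlarge}
For a line bundle $D$ on a projective manifold $V$, choose a very general point $x\in V$ and put
\[\tau(V,D)=\sup\left\{\frac{\ord_x(s)}m\ :\ m\geq1,\ 0\neq s\in H^0(V,mD)\right\},\qquad \tau(V)=\tau(V,K_V).\]
The number $\tau(V)$ is a birational invariant, and $\tau(V)\leq 2g-2$ for a curve of genus $g\geq 2$. Adding an effective divisor to $D$ does not decrease $\tau(V,D)$. A section of $mD$ is determined by its jet of order $\lfloor m\tau(V,D)\rfloor$ at $x$, so
\begin{equation}\label{EqVolume}
\vol(D)\leq\tau(V,D)^{\dim V}.
\end{equation}

Throughout this section, $X$ is as in Theorem~\ref{ThmDichotomy}. The inductive step is the following.

\begin{prop}\label{PropStep}
There is a constant $C\geq1$, depending only on $N$, with the following property. Let $f:X\dashrightarrow B$ be a fibration with $0<\dim B<N$. Assume that its very general fiber $F$ is of general type and that $\tau(F)\leq t$, where $t\geq1$. Then there exist a fibration $B\dashrightarrow B'$ with $\dim B'<\dim B$, a smooth model $W$ of $X$ on which the map to $B'$ is a morphism, and a base point free divisor $A$ on $W$, such that on the very general fiber $F'$ of $W\to B'$,
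\[K_{F'}+A\ \text{ is big}\qquad\text{and}\qquad\tau(F',K_{F'}+A)\leq Ct.\]
\end{prop}

We prove it in the next four subsections. We write $k=\dim F$.

\subsection{A divisor class on the base}
We may replace $B$ by a smooth projective birational model with the following two properties.
\begin{itemize}
\item[(i)] No prime divisor of $X$ is mapped by $f$ into a subset of codimension $\geq2$ of $B$.
\item[(ii)] There is a finite surjective morphism $\pi:\hat B\to B$, with $\hat B$ normal, which is étale outside a reduced simple normal crossing divisor $\Sigma\subset B$. Over $\hat B$ there is a family of stable varieties $\hat h:Z\to\hat B$ whose generic fiber is the canonical model of the base change of the generic fiber of $f$.
\end{itemize}
Indeed, only finitely many divisors violate (i). Each of them induces a divisorial valuation of $\mathbb C(B)$, which can be extracted, and (i) then persists on all higher models.

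For (ii), recall that stable varieties of given dimension and volume have a projective coarse moduli space $\overline{\mathcal M}$~\cite{KolBook}, and that some finite cover $T\to\overline{\mathcal M}$ carries a tautological family \cite[Proposition 2.7]{KolProj}. We make the moduli map $B\dashrightarrow\overline{\mathcal M}$ a morphism. Over a finite extension of $\mathbb C(B)$, the generic point lifts to $T$ and the two generic fibers become isomorphic. The normalization $\hat B$ of $B$ in this extension maps to $T$, and we pull back the family. Finally we blow up $B$ to put the branch locus in normal crossing position, and normalize again in the same field.

Let $W$ be a smooth model of $X$ with morphisms to $X$ and to $B$, and call the latter $h$. Put
\[E_m=h_*\omega_{W/B}^{\otimes m},\qquad \hat E_m=\hat h_*\omega_{Z/\hat B}^{[m]},\qquad r_m=h^0(F,mK_F).\]
The sheaf $E_m$ does not depend on $W$. It is locally free on an open set $B_m$ whose complement has codimension $\geq2$. From now on $m$ is sufficiently large and divisible. Then $\hat E_m$ is locally free and commutes with base change, and it is nef by Fujino's semipositivity theorem~\cite{Fujino}.

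\begin{lmm}\label{LemCompare}
On $\pi^{-1}(B_m)$ we have $\hat E_m\subset\pi^*E_m\subset\hat E_m(m\pi^*\Sigma)$.
\end{lmm}
\begin{proof}
These vector bundles have the same generic fiber, so it suffices to work over the generic point of a prime divisor $D\subset\hat B$. There $\hat B$ is smooth and $\pi$ is flat. The pair $(Z,\hat h^*D)$ is log canonical by inversion of adjunction. As $\hat h^*D$ is Cartier and the generic fiber has canonical singularities, $Z$ has canonical singularities. So $\hat E_m$ can be computed on a resolution of $W\times_B\hat B$.

The first inclusion is now Viehweg's base change lemma \cite[Lemma 3.2]{Viehweg}. Pulling back pluricanonical forms gives $\pi^*(E_m\otimes\omega_B^{\otimes m})\subset\hat E_m\otimes\omega_{\hat B}^{\otimes m}$. The second inclusion follows, since $K_{\hat B/B}\leq\pi^*\Sigma$.
\end{proof}

Taking determinants and pushing forward by $\pi$, we obtain in $N^1(B)_{\mathbb R}$
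\[\Lambda_m:=\frac{c_1(E_m)}{m\,r_m}=M_m+\Delta_m,\qquad M_m=\frac{\pi_*c_1(\hat E_m)}{m\,r_m\deg\pi},\]
where $M_m$ is nef and $\Delta_m$ is a $\mathbb Q$-divisor with $0\leq\Delta_m\leq\Sigma$. By Grothendieck--Riemann--Roch, $c_1(\hat E_m)$ is a polynomial of degree $\leq k+1$ in $m$, while $r_m$ is a polynomial of degree $k$. Hence $M_m$ converges to a nef class $M$. Choose an infinite subset $\mathcal S\subset\{j!:j\geq1\}$ along which $\Delta_m$ converges to an $\mathbb R$-divisor $\Delta$. We put
\[\Lambda=\lim_{m\in\mathcal S}\Lambda_m=M+\Delta,\qquad 0\leq\Delta\leq\Sigma.\]

\subsection{A slope inequality}
Let $\Gamma\subset X$ be a general complete intersection curve of sufficiently large degree. By the Mehta--Ramanathan theorem~\cite{MR}, $\Omega_X|_\Gamma$ is stable of degree $0$. The class $\gamma=f_*\Gamma$ is a movable curve class on $B$. We put $\eta=-K_B\cdot\gamma$.

\begin{lmm}\label{LemSlope}
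We have $\eta>0$ and $\Lambda\cdot\gamma\leq(1+t)\,\eta$.
\end{lmm}
\begin{proof}
Fix $m$. By (i), there is an open set $U\subset X$, with complement of codimension $\geq2$, such that $W\to X$ is an isomorphism over $U$, $f(U)\subset B_m$, and $\mathcal F=\ker(df)$ is a subbundle of $T_U$. We may assume $\Gamma\subset U$.

The map $f^*\Omega_B\to(T_U/\mathcal F)^*$ is generically an isomorphism and $K_X$ is trivial, so $\deg\mathcal F^*|_\Gamma\leq\eta$. The bundle $\mathcal F^*|_\Gamma$ is a nonzero proper quotient of $\Omega_X|_\Gamma$. Hence it has positive degree, and all its quotients have nonnegative degree. It follows that
\[\eta>0\qquad\text{and}\qquad\mu_{\max}(\mathcal F^*|_\Gamma)\leq\eta.\]

The line bundle $\mathcal L=(\omega_U\otimes f^*\omega_B^{-1})^{\otimes m}$ has degree $m\eta$ on $\Gamma$. Let $\mathcal J$ be the vector bundle on $U$ of jets of order $\lfloor mt\rfloor$ of sections of $\mathcal L$ along the leaves of the regular foliation $\mathcal F$. It has a filtration with graded pieces $\mathrm{Sym}^i\mathcal F^*\otimes\mathcal L$ for $0\leq i\leq mt$. Therefore
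\[\mu_{\max}(\mathcal J|_\Gamma)\leq mt\eta+m\eta.\]

Local sections of $E_m$ give sections of $\mathcal L$, and functions on $B$ are constant along the leaves. So taking jets defines an $\mathcal O_U$-linear map $f^*E_m\to\mathcal J$. At a very general point $x$, it sends an $m$-canonical form on the fiber through $x$ to its jet at $x$. It is injective there, because $\tau(F)\leq t$. Thus
\[m\,\Lambda_m\cdot\gamma=\mu(f^*E_m|_\Gamma)\leq\mu_{\max}(\mathcal J|_\Gamma)\leq m(1+t)\eta.\]
We divide by $m$ and pass to the limit.
\end{proof}

\subsection{A Mori fiber space}
Let $\epsilon=1/(2+2t)$, so that $\frac1{4t}\leq\epsilon\leq\frac14$. Lemma~\ref{LemSlope} gives $(K_B+\epsilon\Lambda)\cdot\gamma<0$. Add a small ample class to $\epsilon M$ so as to make it ample and rational, and represent the sum by a general divisor with a small coefficient. Increase the coefficients of $\epsilon\Delta$ slightly to make them rational. In this way we get a $\mathbb Q$-divisor $\Theta$, with simple normal crossing support and coefficients in $[0,\frac12]$, such that
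\[\Theta-\epsilon\Lambda\ \text{ is pseudoeffective}\qquad\text{and}\qquad(K_B+\Theta)\cdot\gamma<0.\]

The pair $(B,\Theta)$ is $\frac12$-log canonical, and $K_B+\Theta$ is not pseudoeffective. By \cite[Corollary 1.3.3]{BCHM}, a $(K_B+\Theta)$-minimal model program $B\dashrightarrow B^+$ ends with a Mori fiber space $\psi:B^+\to B'$. This defines the fibration $B\dashrightarrow B'$.

Let $G$ be a very general fiber of $\psi$, of dimension $u\geq1$, and let $\Theta^+$ be the transform of $\Theta$. As $\Theta^+$ is effective and $\psi$ has relative Picard number $1$, the divisor $\Theta^+|_G$ is nef. So $G$ is a $\frac12$-log canonical Fano variety. Such varieties form a bounded family by Birkar's theorem \cite[Theorem 1.1]{BirkarBAB}. Hence there are integers $\ell$ and $C_1$, depending only on $N$, such that $-\ell K_G$ is very ample and
\[-K_G\cdot(-\ell K_G)^{u-1}\leq C_1.\]

Let $b\in G$ be very general, and let $R$ be the intersection of $u-1$ general members of $|-\ell K_G|$ through $b$. It is a smooth irreducible curve with general tangent direction at $b$. It can be chosen to avoid any given closed subset of codimension $\geq2$ of $G$ not containing $b$.

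The inverse of $B\dashrightarrow B^+$ is an open immersion outside a subset of codimension $\geq2$, so we can view $R$ as a curve in $B$. These curves move in a covering family, and $(K_B+\Theta)\cdot R<0$. Therefore
\begin{equation}\label{EqHeight}
\Lambda\cdot R\leq\epsilon^{-1}\,\Theta\cdot R\leq\epsilon^{-1}C_1\leq4C_1t.
\end{equation}
For a given $m$, we may also assume $R\subset B_m\cap B_{2m}$.

\begin{lmm}\label{LemMaxSlope}
We have $\mu_{\max}(E_m|_R)\leq 2m\,\dfrac{r_{2m}}{r_m}\,\Lambda_{2m}\cdot R$.
\end{lmm}
\begin{proof}
Since $R\not\subset\Sigma$, Lemma~\ref{LemCompare} shows that the pull-back of $E_m|_R$ to a finite cover of $R$ contains a nef subsheaf of full rank. So $E_m|_R$ is nef, and so is $E_{2m}|_R$.

Let $\mathcal G\subset E_m|_R$ be the maximal destabilizing subbundle. Let $\mathcal I$ be the image of the multiplication map $\mathcal G\otimes E_m|_R\to E_{2m}|_R$. Multiplication by a nonzero section is injective on an irreducible fiber, so $\mathcal I$ has rank $\geq r_m$. Its slope is at least $\mu_{\min}(\mathcal G\otimes E_m|_R)\geq\mu(\mathcal G)\geq0$. The quotient of $E_{2m}|_R$ by $\mathcal I$ has nonnegative degree. Thus
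\[r_m\,\mu(\mathcal G)\leq\deg\mathcal I\leq\deg E_{2m}|_R=2m\,r_{2m}\,\Lambda_{2m}\cdot R.\qedhere\]
\end{proof}

\subsection{Proof of Proposition~\ref{PropStep}}
For $D$ sufficiently ample on $B'$, the linear system $|-\ell K_{B^+}+\psi^*D|$ restricts onto $|-\ell K_G|$. Choose $W$ so that it maps to $B^+$ and resolves the rational map given by this system. Let $A$ be the pull-back to $W$ of the hyperplane class.

The very general fiber $F'$ of $W\to B'$ maps to $G$ with general fiber of general type, and $A|_{F'}$ is the pull-back of the ample divisor $-\ell K_G$. So $K_{F'}+aA$ is big for $a\gg0$. Since $K_{F'}=K_W|_{F'}$ is effective,
\[K_{F'}+A=\tfrac1a(K_{F'}+aA)+(1-\tfrac1a)K_{F'}\]
is big as well.

Let $x\in F'$ be very general, with image $b\in G$, and let $s$ be a nonzero section of $m(K_{F'}+A)$. Replacing $s$ by a power does not change $\ord_x(s)/m$, so we may assume that $2m\in\mathcal S$ is as large as we wish. As $G$ is very general, the formation of $E_m$ commutes with restriction to $G$. Hence, outside a subset of codimension $\geq2$ of $G$, the section $s$ defines a section $\tilde s$ of
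\[E_m\otimes\mathcal O_G\big(m(1-\ell)K_G\big).\]

Let $j=\ord_b(\tilde s)$. For a general curve $R$ through $b$ as above, $\tilde s|_R$ vanishes to order exactly $j$ at $b$. It therefore spans a line subbundle of degree $\geq j$, and we get
\[j\leq\mu_{\max}(E_m|_R)+m\ell C_1.\]

The initial term of $\tilde s$ at $b$ is a nonzero element of $\mathrm{Sym}^j\Omega_{G,b}\otimes H^0(F_b,mK_{F_b})$, where $F_b$ is the fiber of $h$ over $b$. Each of its nonzero coefficients vanishes at $x$ to order at most $mt$. Hence $\ord_x(s)\leq j+mt$.

We now apply Lemma~\ref{LemMaxSlope} and let $2m$ tend to infinity in $\mathcal S$. Since $r_{2m}/r_m\to2^k$, inequality (\ref{EqHeight}) gives
\[\tau(F',K_{F'}+A)\leq t+\ell C_1+2^{k+1}\Lambda\cdot R\leq(1+\ell C_1+2^{N+2}C_1)\,t.\]
This proves the proposition.\qed

\subsection{Proof of Theorem~\ref{ThmDichotomy}}
Assume that (b) does not hold. Start with $f$ and $t=2g-2$, and apply Proposition~\ref{PropStep}. If $\dim B'>0$, then $F'$ is of general type and $\tau(F')\leq\tau(F',K_{F'}+A)\leq Ct$. So the proposition applies again to $X\dashrightarrow B'$.

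After at most $N-1$ steps the base is a point. We then have a smooth model $W$ of $X$ and a base point free divisor $A$ such that $K_W+A$ is big and, by (\ref{EqVolume}),
\[\vol(K_W+A)\leq\big(C^{N-1}(2g-2)\big)^N.\]
Let $A'\in|2A|$ be smooth. By \cite[Theorem 1.3]{HMX} applied to the pair $(W,\frac12A')$, the system $|m(K_W+A)|$ is birational for some $m$ depending only on $N$. Hence $\Deg(X)\leq m^N\vol(K_W+A)$, which proves (a).\qed

\section{Fibrations with fibers not of general type}\label{SecLag}
In this section we prove Proposition~\ref{PropCaseB}. We use the following facts about a projective hyper-Kähler manifold $X$ of dimension $2n$.
\begin{itemize}
\item[(F1)] An effective $\mathbb Q$-divisor whose class lies in the closure of the movable cone becomes nef on a projective hyper-Kähler birational model of $X$ \cite{MZ}.
\item[(F2)] A class $L\in\mathrm{Pic}(X)$ with $q(L)>0$ can be moved into the closure of the movable cone by a change of sign and reflections in prime exceptional divisors \cite[Section 6]{Markman}. The resulting class is big.
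\item[(F3)] If $L$ is a nontrivial nef line bundle with $q(L)=0$, then a multiple of $L$ is the pull-back of an ample line bundle by a Lagrangian fibration $p:X\to Y$ (\cite[Theorem 1.2]{EM}, \cite{OAI}).
\item[(F4)] The base $Y$ of a Lagrangian fibration is a $\mathbb Q$-factorial klt Fano variety of Picard number $1$, and the general fiber is an abelian variety \cite{Matsushita}.
\item[(F5)] The hyper-Kähler manifolds of dimension $2n$ with a Lagrangian fibration belong to finitely many deformation classes \cite[Theorem B]{EFGMS}.
\end{itemize}

\subsection{Reduction to a Lagrangian fibration}\label{SubReduction}
Let $X\dashrightarrow B\dashrightarrow B'$ be as in (b). Let $\mu:W\to X$ resolve both maps, and let $C\subset W$ be a general fiber of $W\to B$. Let $H$ be the pull-back to $W$ of a general very ample divisor on $B'$, and put $H_X=\mu_*H$. With $E_i$ the $\mu$-exceptional prime divisors, write
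\begin{equation}\label{EqDiscrep}
K_W=\sum a_iE_i,\qquad\mu^*H_X=H+\sum\nu_iE_i,\qquad a_i\geq1,\quad\nu_i\geq0.
\end{equation}

For small $\lambda>0$ we have $K_W+\lambda H\geq\lambda\mu^*H_X$. If $H_X$ were big, the very general fiber of $W\to B'$ would thus be of general type; this is the argument of~\cite{AC}. So $H_X$ is a nonzero movable divisor which is not big. By (F1) and (F3), after replacing $X$ by a birational hyper-Kähler model, we may assume that $H_X$ is the pull-back of an ample $\mathbb Q$-divisor by a Lagrangian fibration $p:X\to Y$.

Let $e\in\mathrm{Pic}(X)$ be the primitive class on the ray of $H_X$, so that $q(e)=0$. Let $\delta_X$ be the absolute value of the discriminant of $H^2(X,\mathbb Z)$. By (F5), $\delta_X$ and the Fujiki constant of $X$ are bounded in terms of $n$.

It suffices to find $L_0\in\mathrm{Pic}(X)$ with
\begin{equation}\label{EqGoal}
0<q(L_0,e)\leq C''_n\,g^2,
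\end{equation}
where $C''_n$ depends only on $n$. Indeed, $q(L_0+je)=q(L_0)+2j\,q(L_0,e)$ lies in the interval $(0,2q(L_0,e)]$ for some $j\in\mathbb Z$. Proposition~\ref{PropCaseB} then follows from (F2), (F1) and the Fujiki relation. We construct $L_0$ in two ways, according to whether $p$ contracts $C$.

\subsection{Proof of Proposition~\ref{PropCaseB}; horizontal curves}
\begin{lmm}\label{LemLct}
There is a number $\theta_n>0$, depending only on $n$, and an ample Cartier divisor $A_Y$ on $Y$, such that $(X,\theta_n\,p^*D)$ is log canonical for every effective $\mathbb Q$-divisor $D\sim_{\mathbb Q}A_Y$.
\end{lmm}
\begin{proof}
On a sufficiently high smooth model $Y'\to Y$, the canonical bundle formula~\cite{Ambro} gives
\[K_{Y'}+B_{Y'}+M_{Y'}\sim_{\mathbb Q}0,\]
where $B_{Y'}$ is the discriminant, $(Y',B_{Y'})$ is sub-klt, and $M_{Y'}$ is the moduli part. By \cite[Theorem C]{EFGMS}, we may assume that $IM_{Y'}$ is base point free for an integer $I\geq2$ depending only on $n$. Let $S\in|IM_{Y'}|$ be general, and let $\Xi$ be the push-forward of $B_{Y'}+\frac1IS$ to $Y$. Then $(Y,\Xi)$ is klt and $K_Y+\Xi\sim_{\mathbb Q}0$.

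By the ascending chain condition for log canonical thresholds \cite[Theorem 1.1]{HMX}, the coefficients of $\Xi$ lie in a DCC set depending only on $n$. Hence $(Y,\Xi)$ is $\epsilon_n$-log canonical for some $\epsilon_n>0$ depending only on $n$ \cite[Lemma 2.48]{BirkarComp}. By (F4) and \cite[Theorem 1.1]{BirkarBAB}, $Y$ lies in a bounded family. So we can take $A_Y=-lK_Y$ very ample of bounded degree, with $l\geq2$.

The divisor $A_Y-\Xi$ is ample. In this situation, \cite[Theorem 1.8]{BirkarBAB} provides $\theta_n>0$, depending only on $n$, $\epsilon_n$ and the bound on the degree, such that $(Y,\Xi+\theta_nD)$ is log canonical for all effective $D\sim_{\mathbb Q}A_Y$. A fortiori, the discriminant of $(X,\theta_np^*D)\to Y$ has coefficients $\leq1$ on every model of $Y$. Every vertical divisor over $X$ dominates a divisor on some such model, so $(X,\theta_np^*D)$ is log canonical.
\end{proof}

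Assume that $p$ does not contract $C$, so that $e\cdot C>0$. We argue as in the Noether--Fano inequality. Write $H_X=\lambda\,p^*D$ with $D\sim_{\mathbb Q}A_Y$ effective and $\lambda>0$. In the notation of (\ref{EqDiscrep}), Lemma~\ref{LemLct} gives $\theta_n\nu_i/\lambda\leq a_i+1\leq2a_i$. Since $H\cdot C=0$, $E_i\cdot C\geq0$ and $K_W\cdot C=2g-2$, we find
\[e\cdot C\ \leq\ p^*A_Y\cdot C\ =\ \frac1\lambda\sum\nu_i\,E_i\cdot C\ \leq\ \frac2{\theta_n}(2g-2).\]

Let $\beta\in H^2(X,\mathbb Q)$ be defined by $q(\beta,\alpha)=\alpha\cdot C$ for all $\alpha$. Then $L_0=\delta_X\beta$ is integral and of type $(1,1)$, and $q(L_0,e)=\delta_X\,(e\cdot C)$. This proves (\ref{EqGoal}) in this case.

\subsection{Proof of Proposition~\ref{PropCaseB}; vertical curves}
Assume now that $p$ contracts $C$, so that $p$ factors rationally through $f:X\dashrightarrow B$. Let $K=\mathbb C(Y)$. The generic fiber $P$ of $p$ is a torsor under an abelian variety $J$ over $K$. The next lemma is well known (see~\cite{Oguiso}).

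\begin{lmm}\label{LemSimple}
For a general fiber $X_y$ of $p$, the kernel of $H^2(X,\mathbb Q)\to H^2(X_y,\mathbb Q)$ is $e^\perp$. The abelian variety $J$ is simple over $K$.
\end{lmm}
\begin{proof}
The class of $X_y$ is proportional to $e^n$, so the Fujiki relation gives $\int_{X_y}\alpha^n=c\,q(\alpha,e)^n$ with $c>0$. The kernel is thus contained in $e^\perp$. Conversely, for $\alpha\in e^\perp$ and $\omega$ ample, polarizing this identity gives
\[\int_{X_y}\alpha\,\omega^{n-1}=\int_{X_y}\alpha^2\omega^{n-2}=0.\]
As $X_y$ is Lagrangian, $\alpha|_{X_y}$ is of type $(1,1)$. It therefore vanishes by the Hodge index theorem.

Line bundles on $P$ extend to $X$, so their numerical classes are all proportional to an ample class. If $0\neq J'\subsetneq J$ were an abelian subvariety over $K$, the pull-back of an ample line bundle on $P/J'$ would contradict this.
\end{proof}

Let $Q=\Alb^{2g-2}(P)$ be the $J$-torsor which receives the sums of zero-cycles of degree $2g-2$ on $P$. To a general point of $B$ we associate the sum of a canonical divisor of the corresponding curve. This defines a rational map $B_K\dashrightarrow Q$ over $K$.

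Its composition with $f$ is a rational map $P\dashrightarrow Q$ between torsors under an abelian variety. It is therefore a morphism, equivariant for an endomorphism of $J$ defined over $K$. It contracts the fibers of $f$, so this endomorphism is not an isogeny. By Lemma~\ref{LemSimple} it is zero. The map is thus constant, and its value is a $K$-point of $Q$. Using this point to identify $Q$ with $J$, we get a $K$-morphism
\[\rho:P\to Q\cong J,\qquad x\mapsto(2g-2)\,x.\]
Over $\overline K$, it is the multiplication by $2g-2$ up to a translation.

Since $e$ is primitive, there is $\alpha\in H^2(X,\mathbb Z)$ with $0<q(\alpha,e)\leq\delta_X$. By Lemma~\ref{LemSimple}, the integral class $\alpha|_{X_y}$ is a rational multiple of the restriction of an ample class of $X$. So it defines a Galois invariant class $\xi\in\mathrm{NS}(J_{\overline K})$, and hence a homomorphism $\phi_\xi:J\to J^\vee$ over $K$. The pull-back of the Poincaré bundle by $(\mathrm{id},\phi_\xi)$ is a line bundle on $J$ of class $2\xi$.

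Pull this line bundle back by $\rho$, and extend the result to a line bundle $L_0$ on $X$. Then $L_0$ and $2(2g-2)^2\alpha$ have the same restriction to $X_y$. By Lemma~\ref{LemSimple},
\[0<q(L_0,e)=2(2g-2)^2q(\alpha,e)\leq2\delta_X(2g-2)^2.\]
This proves (\ref{EqGoal}), and completes the proof of Proposition~\ref{PropCaseB}.\qed

\section{Hyper-Kähler manifolds of bounded fibering genus}\label{SecFinite}
\begin{proof}[Proof of Theorem~\ref{ThmFinite}]
By (\ref{EqVoisin}) we have $n\leq g$, so we may fix $n$. By Theorem~\ref{ThmMain}, $X$ is birational to a hypersurface of bounded degree. Resolution of singularities and Noetherian induction give finitely many smooth projective families over connected bases such that $X$ is birational to a fiber $W$ of one of them. Each family carries a line bundle $H$, the pull-back of the hyperplane class, which is globally generated and is big on the fibers.

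By the invariance of semipositively twisted plurigenera~\cite{Paun}, the function $\lambda\mapsto\vol(K_W+\lambda H)$ on $\mathbb Q_{>0}$ is the same for all fibers of a given family. It does not change when we blow up $W$ and pull back $H$, so we may assume that there is a birational morphism $\mu:W\to X$. Put $H_X=\mu_*H$. As in (\ref{EqDiscrep}),
\[K_W+\lambda H=\lambda\,\mu^*H_X+\sum(a_i-\lambda\nu_i)E_i,\]
and the last sum is effective and exceptional for small $\lambda$. Hence
\[\vol(H_X)=\lim_{\lambda\to0}\lambda^{-2n}\,\vol(K_W+\lambda H)\]
takes only finitely many values.

The divisor $H_X$ is big and movable. By (F1), it becomes a nef and big line bundle $L$ on a birational hyper-Kähler model $X'$, and $L^{2n}=\vol(H_X)$ is bounded. By~\cite{Huybrechts}, $X'$ is deformation equivalent to $X$, and $L$ becomes ample on a very general small deformation of the pair $(X',L)$. Polarized manifolds of given dimension with trivial canonical bundle and bounded degree form a bounded family~\cite{KM}. So only finitely many deformation classes occur. In particular there are finitely many Fujiki constants, and the bound on $L^{2n}$ gives a bound on $q(L)$.
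\end{proof}

\end{document}
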